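\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On the series that satisfy two modular equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all formal Laurent series $f(q)$ that are algebraically dependent with both $f(q^a)$ and $f(q^b)$, where $a$ and $b$ are multiplicatively independent. Our main result is that such a series is an algebraic function either of $q$ or of the modular invariant $j(q)$. Nothing is assumed about convergence, about the coefficients, or about the shape of the two relations.

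As a consequence, we settle a 1996 conjecture of Cohn and McKay: a normalized series that satisfies modular equations of two distinct prime orders is either $q^{-1}+cq$ or the Hauptmodul of a congruence group of genus zero. Up to twists by roots of unity, only finitely many series occur.

The proof follows the propagation of branch points along two commuting algebraic correspondences. It relies on Willis's theory of tidy subgroups and on Margulis's commensurator theorem.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $q=e^{2\pi iz}$, and let $j=q^{-1}+744+196884q+\cdots$ be the modular invariant. We write a formal series as $f(q)$ or as $f(z)$, whichever is more convenient. Given an integer $a\ge2$, call a nonconstant series $f\in\CC((q))$ \emph{$a$-dependent} if
$$P(f(q),f(q^a))=0$$
for some nonzero $P\in\CC[X,Y]$. The series $q$ and $j$ are $a$-dependent for every $a$. A single value of $a$ imposes very little: by B\"ottcher's construction, every polynomial $R$ of degree $a$ admits a series $f$ with $f(q^a)=R(f(q))$.

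The most studied relations are those that imitate the classical ones for $j$. Let $f=q^{-1}+\sum_{n\ge1}c_nq^n$ (we call such a series \emph{normalized}), and let $\ell$ be a prime. One says that $f$ satisfies a \emph{modular equation of order $\ell$} if $\Phi_\ell(f(q),f(q^\ell))=0$ for a symmetric polynomial $\Phi_\ell$ that is monic of degree $\ell+1$ in each variable. Symmetry and the substitution $z\mapsto z+1$ then exhibit all the roots:
\begin{equation}\label{modeq}
\Phi_\ell(f(z),Y)=\bigl(Y-f(\ell z)\bigr)\prod_{k=0}^{\ell-1}\left(Y-f\Bigl(\frac{z+k}{\ell}\Bigr)\right).
\end{equation}

Mahler \cite{Mah} began the study of the formal solutions of such equations, and found that one equation can leave free parameters. At the other extreme, Cummins and Gannon \cite{CG} showed that modular equations of \emph{all} orders $n\equiv1\pmod N$ force a series with algebraic integer coefficients to be either $q^{-1}+cq$ or a \emph{Hauptmodul}, i.e., a generator of the function field of a modular curve of genus zero. This is the conceptual source of the genus zero property in monstrous moonshine; see also Carnahan \cite{Car}. Assuming equations of infinitely many prime orders, Kozlov \cite{Koz} proved convergence on the upper half-plane $\HH$ and the existence of local symmetries.

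Cohn and McKay \cite{CM} predicted that two primes are already enough, and confirmed this by machine computation for the primes $2$ and $3$. Their prediction may be phrased as follows.

\begin{conjecture}[\cite{CM}]\label{conj}
Only a bounded number of normalized series satisfy modular equations of two given distinct prime orders, and they are essentially the known modular invariants.
\end{conjecture}

Rigidity in two bases is known for some other classes of functional equations. Adamczewski and Bell \cite{AB} proved that a series satisfying \emph{linear} Mahler equations in two multiplicatively independent bases is rational (see also \cite{SS}). For equations $f(q^a)=R(f(q))$, one has Ritt's theorem on commuting rational functions \cite{Ritt} and the work of Medvedev, Nguyen and Scanlon \cite{MNS}. These results do not cover implicit relations such as those of $j$. Our main theorem treats arbitrary relations $P$.

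\begin{theorem}\label{main}
Let $a,b\ge2$ be multiplicatively independent integers. A nonconstant series $f\in\CC((q))$ is both $a$-dependent and $b$-dependent if and only if it is algebraic over $\CC(q)$ or over $\CC(j(q))$.
\end{theorem}

From this we will obtain Conjecture \ref{conj}, in the following precise form. A \emph{twist} of $f$ is a series $\zeta f(\zeta q)$, where $\zeta$ is a root of unity.

\begin{theorem}\label{CMthm}
Suppose that a normalized series $f\in\CC((q))$ satisfies modular equations of two distinct prime orders. Then either $f=q^{-1}+cq$, where $c$ is zero or a root of unity, or $f$ is the Hauptmodul of a discrete subgroup of $\PSL_2(\RR)$ that has genus zero and contains a principal congruence subgroup. As the two primes vary, only finitely many series occur up to twist. For two given primes, only finitely many series occur.
\end{theorem}

Our interest in modular equations starts from a device of Judge, Keith and Zanello \cite{JKZ} in the study of the partition function $p(n)$. If $F=\sum p(n)q^{24n-1}$, seven of their congruences amount to
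$$F(\ell z)+\sum_{k=0}^{\ell-1}F\Bigl(\frac{z+k}{\ell}\Bigr)\equiv F(z)^\ell\pmod 2,$$
for the primes $5\le\ell\le23$. Since $F\equiv j(3z)^{1/3}$, this is the sum of the roots in (\ref{modeq}), read modulo $2$. They use these identities to transport a property that nobody can compute: if one term has many odd coefficients, then so must another. Our argument in characteristic zero is loosely analogous, with branch points in place of odd coefficients. The relation for one base forces a branch point of the other relation to reappear at neighboring points, and this confines all branching to a finite set.

To state the outcome we need some notation. Let $\Omega$ be an algebraically closed field of transcendence degree one over $\CC$. A \emph{function field} is a finitely generated extension $K\ne\CC$ of $\CC$ inside $\Omega$; let $X$ be its compact Riemann surface. For $h\in\Aut(\Omega/\CC)$, put $K_h=h(K)$, and let $Y_h$ be the Riemann surface of the compositum $KK_h$. The inclusion of $K$ and the map $h:K\to K_h$ give two maps
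$$\pi_0,\pi_1:Y_h\longrightarrow X,$$
whose ramification indices at $y$ we denote by $e_0(y)$ and $e_1(y)$.

An \emph{orbifold structure} on $X$ is a function $\nu:X\to\{1,2,\dots,\infty\}$ that equals $1$ outside a finite set. We say that $h$ is \emph{\'etale} if, for some function field $K$, there are orbifold structures $\nu$ on $X$ and $\nu'$ on $Y_h$ such that
\begin{equation}\label{cover}
\nu(\pi_i(y))=e_i(y)\,\nu'(y)\qquad(y\in Y_h,\ i=0,1).
\end{equation}
In other words, both maps are coverings of orbifolds. Theorem \ref{main} rests on the next two results.

\begin{theorem}\label{commute}
Let $H\cong\ZZ^2$ be a subgroup of $\Aut(\Omega/\CC)$, no nontrivial element of which fixes an element of $\Omega\setminus\CC$. Then some nontrivial element of $H$ is \'etale.
\end{theorem}

\begin{theorem}\label{cusp}
Suppose that $\Omega$ is a subfield of the field $\bigcup_n\CC((q^{1/n}))$ of Puiseux series. If, for some positive rational $r\neq1$, the substitution $q\mapsto q^r$ restricts to an \'etale automorphism of $\Omega$, then $q\in\Omega$ or $j(q)\in\Omega$.
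\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The condition is sufficient because $q$ and $j$ are dependent in every base. Conversely, let $\Omega$ be the algebraic closure of $\CC(f)$ in the field of Puiseux series. The substitution $q\mapsto q^a$ maps $\Omega$ onto the algebraic closure of $\CC(f(q^a))$, which is again $\Omega$, and the same holds for $b$. Hence the substitutions $q\mapsto q^r$, with $r\in a^{\ZZ}b^{\ZZ}$, form a subgroup $H\cong\ZZ^2$ of $\Aut(\Omega/\CC)$. For $r\ne1$, such a substitution fixes only the constants. Theorems \ref{commute} and \ref{cusp} now show that $\Omega$ contains $q$ or $j(q)$.
\end{proof}

We prove Theorem \ref{commute} in the next section, and Theorems \ref{cusp} and \ref{CMthm} in the last one.

\section{Algebraic proofs}

Throughout this section, $H$ is as in Theorem \ref{commute} and is written additively. Our first task is to choose a good function field, and for this we use a theorem of Willis.

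\begin{theorem}[\cite{Wil}, Sections 5 and 6]\label{willis}
Let a finitely generated abelian group $H$ act by automorphisms on a totally disconnected, locally compact group. Then there are a compact open subgroup $U$, finitely many integers $t_i>1$, and nonzero homomorphisms $\rho_i:H\to\ZZ$, such that
$$[g(U):g(U)\cap U]=\prod_i t_i^{\max(\rho_i(g),0)}\qquad\text{for all }g\in H.$$
\end{theorem}

(In Willis's terminology, $U$ is tidy for $H$, and the product is the scale of $g$.)

The group $\Aut(\Omega/\CC)$, with the topology of pointwise convergence, is totally disconnected and locally compact. Its compact open subgroups are the groups $\Gal(\Omega/K)$, for $K$ a function field \cite[Section 6.3]{Shi}. We apply Theorem \ref{willis} to the action of $H$ by conjugation and change the signs of the $\rho_i$. This gives a function field $K=K_0$, fixed from now on, such that
\begin{equation}\label{degree}
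d(g):=[K_0K_g:K_0]=\prod_i t_i^{\max(\rho_i(g),0)}.
\end{equation}
The maps $\pi_0,\pi_1:Y_g\to X$ have degrees $d(g)$ and $d(-g)$. The ratio $\Delta(g)=d(g)/d(-g)$ is a homomorphism from $H$ to $\QQ_{>0}$.

Call $g,h\in H$ \emph{compatible} if $\rho_i(g)\rho_i(h)\ge0$ for all $i$. Let $[u,w]$ be the set of those $g\in H$ for which $g-u$ and $w-g$ are compatible.

\begin{lemma}\label{interval}
If $g\in[u,w]$, then $K_g\subseteq K_uK_w$, and the fields $K_uK_g$ and $K_gK_w$ are linearly disjoint over $K_g$.
\end{lemma}

\begin{proof}
By (\ref{degree}),
$$[K_uK_w:K_u]\le[K_uK_gK_w:K_u]\le d(g-u)\,d(w-g)=d(w-u)=[K_uK_w:K_u].$$
Both inequalities are therefore equalities, and these are the two claims.
\end{proof}

For $g\ne0$, the \emph{$g$-graph} has the points of $X$ as vertices, and one edge from $\pi_0(y)$ to $\pi_1(y)$ for each $y\in Y_g$. Reversing all edges gives the $(-g)$-graph. An edge $y$ is \emph{plain} if $e_0(y)=e_1(y)=1$. Let $S_g$ be the finite set of endpoints of the edges that are not plain. A vertex outside $S_g$ has exactly $d(g)$ outgoing and $d(-g)$ incoming edges. If a directed path of plain edges, possibly empty, leads from $x$ to $x'$, we call $x$ an \emph{ancestor} of $x'$, and $x'$ a \emph{descendant} of $x$.

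Part of the next lemma is a bound on finite invariant sets of a correspondence. Bounds of this kind are known (see Bella\"iche \cite{Bel} and Krishnamoorthy \cite{Kri}), but we include a short argument.

\begin{lemma}\label{graph}
Let $g\ne0$, and consider the $g$-graph.
\begin{enumerate}
\item If $\Delta(g)<1$, only finitely many vertices have finitely many ancestors.
\item If $\Delta(g)=1$, the set $Z$ of vertices having both finitely many ancestors and finitely many descendants is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $A$ be a finite set that contains all ancestors of its elements. At least $d(-g)(|A|-|S_g|)$ plain edges end in $A$. They all start in $A$, so their number is at most $d(g)|A|$. Since $d(g)<d(-g)$, this bounds $|A|$. A finite union of such sets is another one, and the claim follows.

(2) Divide $Z$ into classes, two vertices being equivalent if each is an ancestor of the other. Every class is finite, and only finitely many classes meet $S_g$. If a class $E$ misses $S_g$, then as many edges enter $E$ from outside as leave it.

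Consider first the classes for which this number is zero. They satisfy $\pi_0^*E=\pi_1^*E$ as divisors. Suppose that there were three of them, $E,E',E''$. Let $\omega$ be the differential on $X$ with simple poles, residue divisor $|E'|E-|E|E'$, and purely imaginary periods. Then $\pi_0^*\omega-\pi_1^*\omega$ is holomorphic with purely imaginary periods, so it vanishes. The same is true of the differential $\omega'$ built from $E$ and $E''$. Hence $g$ fixes the nonconstant function $\omega/\omega'$, contrary to our hypothesis on $H$.

To count the other classes, match the incoming and the outgoing edges at each vertex outside $S_g$. This splits the plain edges into directed trails, which stop when they reach $S_g$. Each trail is a cycle, or is infinite, or is one of finitely many finite trails with both ends in $S_g$. The trail of an edge entering $E$ from outside is not a cycle, because $E$ is a full class. All its vertices are ancestors or descendants of points of $E$, so it is not infinite. Thus $E$ meets a trail of the third kind, and there are finitely many such $E$.
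\end{proof}

We now set up a way of following a branch point. A \emph{marking} is a pair $(v,\gamma)$, where $v$ is a nontrivial valuation of $\Omega$ that is trivial on $\CC$, and $\gamma\in\Aut(\Omega/\CC)$ satisfies $v\circ\gamma=v$. For $u\in H$, let $x(u)\in X$ be the point defined by the restriction of $v\circ u$ to $K$. The restriction of $v\circ u$ to $KK_g$ gives an edge of the $g$-graph from $x(u)$ to $x(u+g)$. Put
$$C=\{u\in H:\gamma\text{ fixes }K_u\text{ pointwise}\}.$$
Replacing the marking by $(v\circ u,u^{-1}\gamma u)$ moves the origin of $H$ to $u$. We will use two facts repeatedly.
\begin{enumerate}
\item[(A)] If $u,w\in C$, then $[u,w]\subseteq C$.
\item[(B)] If $u\in C$ and $K_uK_w/K_u$ is unramified at $v$, then $w\in C$.
\end{enumerate}
The first follows from Lemma \ref{interval}. The second holds because all residue fields equal $\CC$, so that $\gamma$ lies in the inertia group of $v$ over $K_u$.

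\begin{lemma}\label{glue}
Let $w$ be compatible with $g\neq0$, and take a marking with $0\in C$. Let
$$\cdots\to x_2\to x_1\to x_0=x(0)$$
be a finite or infinite path of plain edges in the $g$-graph. Then there is a marking, with data $x'$ and $C'$, such that $C'\cap[0,w]=C\cap[0,w]$, and such that $x'(-ng)=x_n$ and $-ng\in C'$ for every vertex $x_n$ of the path.
\end{lemma}

\begin{proof}
Let $T_n$ be the closed set of those $\sigma\in\Gal(\Omega/K_0K_w)$ for which $v\circ\sigma$ induces the given edges between $-ng$ and $0$. Clearly $T_0\ne\emptyset$. Suppose that $\sigma\in T_n$ and that the path continues. Its next edge is a place of $K_{-(n+1)g}K_{-ng}$ lying above the place that $v\circ\sigma$ induces on $K_{-ng}$. By Lemma \ref{interval}, the group $\Gal(\Omega/K_{-ng}K_w)$ acts transitively on the $K_{-ng}$-embeddings of this field in $\Omega$. It therefore contains a $\sigma'$ such that $v\circ\sigma\sigma'$ induces the required place. Since $K_{-ng}K_w$ contains $K_{-ig}$ for $0\le i\le n$, we have $\sigma\sigma'\in T_{n+1}$.

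By compactness, some $\sigma$ belongs to all the $T_n$. Take the marking $(v\circ\sigma,\sigma^{-1}\gamma\sigma)$. As $\sigma$ fixes $K_u$ pointwise for every $u\in[0,w]$, the sets $C$ and $C'$ agree on $[0,w]$. Finally, $-ng\in C'$ by (B) and induction, because the edges are plain.
\end{proof}

The following lemma is the central step. It says that, outside a finite set of points, if $C$ contains a ray then it also contains the neighboring rays.

\begin{lemma}\label{turn}
Let $g\ne0$ satisfy $\Delta(g)\le1$. Let $\Sigma_g$ be the set of points $x(0)$ of all markings such that $C$ contains $ng$ for every $n\ge0$, but omits some element compatible with $g$. Then $\Sigma_g$ is finite.
\end{lemma}

\begin{proof}
Take such a marking, and let $u\notin C$ be compatible with $g$. Since $u\in[0,u+ng]$, fact (A) gives $u+ng\notin C$ for all $n\ge0$. Hence all the points $x(ng)$ lie in $\Sigma_g$. Choose $N>0$ so large that $Ng-u$ is compatible with $g$. Let $R\subset X$ be the finite set of branch points of $\pi_0:Y_u\to X$.

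We claim that all ancestors of $x(0)$ in the $g$-graph lie in $R$. Apply Lemma \ref{glue} to a plain path of length $n$ ending at $x(0)$, with $w=u+Ng$. Since $u$ and $Ng$ lie in $[0,w]$, we obtain
$$-ng\in C',\qquad Ng\in C',\qquad u\notin C'.$$
Now $u\in[u-ng,Ng]$, so $u-ng\notin C'$ by (A). By (B), the initial vertex $x'(-ng)$ lies in $R$, as claimed.

Thus every point of $\Sigma_g$ has finitely many ancestors. If $\Delta(g)<1$, we are done by Lemma \ref{graph}(1).

Assume that $\Delta(g)=1$. We claim that all descendants of $x(Ng)$ also lie in $R$. Given a plain path of length $n$ starting at $x(Ng)$, move the origin to $Ng$, and apply Lemma \ref{glue} with $-g$ in place of $g$ and with $w=(u-Ng)+(-Ng)$. In the original coordinates, this gives
$$0\in C',\qquad (N+n)g\in C',\qquad u\notin C'.$$
By (A) we have $u+(N+n)g\notin C'$, and so $x'((N+n)g)\in R$ by (B).

Therefore $x(Ng)$ belongs to the finite set $Z$ of Lemma \ref{graph}(2). Consider the first term of the sequence $x(0),x(g),x(2g),\dots$ that lies in $S_g\cup Z$. It belongs to $\Sigma_g$, and $x(0)$ is one of its ancestors. So $\Sigma_g$ consists of ancestors of points of the finite set $\Sigma_g\cap(S_g\cup Z)$, each of which has finitely many ancestors.
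\end{proof}

We can now prove Theorem \ref{commute}. The last step adapts to correspondences a comparison of orbifold Euler characteristics that is familiar for rational maps; compare Pakovich \cite{Pak}.

\begin{proof}[Proof of Theorem \ref{commute}]
\emph{Step 1: the choice of a direction.} Extend $\log\Delta$ and the $\rho_i$ linearly to the plane $H\otimes\RR$, and call the lines $\ker\rho_i$ \emph{walls}. Let $L$ be a line through the origin on which $\log\Delta$ vanishes, chosen rational if $\Delta$ is trivial. Let $\Pi$ be a closed half-plane bounded by $L$ on which $\log\Delta\le0$.

If $L$ is rational, let $h$ be a nonzero element of $L\cap H$, and put $M=\{nh:n\ge0\}$. If $L$ is irrational, one of its rays lies in a component $D$ of the complement of the walls. In that case, take $h\in D\cap H$ outside $\Pi$, and put $M=\overline D\cap H$.

In both cases, $M$ is a semigroup of pairwise compatible elements, each of which lies in $[0,nh]$ for large $n$. In the first case $\Delta(h)=1$. In the second, $\Delta$ takes values on $M$ both above and below $1$. Moreover, there are nonzero elements
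\begin{equation}\label{chain}
-h=g_0,\ g_1,\ \dots,\ g_k=h
\end{equation}
of $H$, consecutive ones being compatible, with $\Delta(g_i)\le1$ for $i<k$. To find them, rotate from $-h$ through $\Pi$, by angles smaller than $\pi$, stopping at a lattice vector on every wall. Continue until $h$ is reached in the first case, and until a lattice vector of $D\cap\Pi$ is reached in the second.

\emph{Step 2: the branching is finite.} Let $B\subseteq X$ be the set of all branch points of the maps $\pi_0:Y_{nh}\to X$, for $n\ge1$. Equivalently, $B$ is the set of points $x(0)$ of the markings with $0\in C$ and $nh\notin C$ for some $n\ge1$. We show that $B$ is finite.

For such a marking, the edges of the path $x(0)\to x(h)\to\dots\to x(nh)$ are not all plain, by (B). The first one that is not plain starts at a point of $B\cap S_h$. Hence every point of $B$ is an ancestor, in the $h$-graph, of a point of the finite set $B\cap S_h$.

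Suppose that $B$ is infinite. By K\"onig's lemma, some point of $B$ is then the end of an infinite plain path with distinct vertices. Lemma \ref{glue}, with $g=h$ and $w=nh$, gives a marking such that $nh\notin C$, while $-ih\in C$ for all $i\ge0$ and the points $x(-ih)$ are distinct. By Lemma \ref{turn}, one of these points lies outside $\Sigma_{g_0}\cup\dots\cup\Sigma_{g_{k-1}}$. Move the origin there.

Now $C$ contains all nonnegative multiples of $g_0$, and omits a positive multiple of $h$. Since $x(0)\notin\Sigma_{g_0}$, the set $C$ contains all nonnegative multiples of $g_1$. Continuing along (\ref{chain}), it contains all nonnegative multiples of $g_k=h$. This contradiction shows that $B$ is finite.

\emph{Step 3: the orbifold.} For $x\in X$, let $\nu(x)$ be the least common multiple of all ramification indices above $x$ of all the maps $\pi_0:Y_g\to X$ with $g\in M$. If these indices are unbounded, put $\nu(x)=\infty$. By Lemma \ref{interval}, each field $K_0K_g$ with $g\in M$ lies in some $K_0K_{nh}$. Thus $\nu=1$ outside $B$, and $\nu$ is an orbifold structure.

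Let $g\in M$ and $y\in Y_g$. Write $x=\pi_0(y)$, $x'=\pi_1(y)$ and $e_i=e_i(y)$. We claim that
\begin{equation}\label{ineq}
\frac{e_0}{\nu(x)}\le\frac{e_1}{\nu(x')},
\end{equation}
where $1/\infty=0$. We may assume that $\nu(x)$ is finite. Let $g'\in M$, and let $y'\in Y_{g'}$ be a point with $\pi_0(y')=x'$ and $e_0(y')=e'$. By Lemma \ref{interval}, $Y_{g+g'}$ is the normalization of the fiber product $Y_g\times_XY_{g'}$. It thus has a point above $(y,y')$; let $m$ be its ramification index over $y$. Then $e_0m$ divides $\nu(x)$, and $e'$ divides $e_1m$. So every such $e'$ divides $e_1\nu(x)/e_0$. The same is then true of $\nu(x')$, which proves (\ref{ineq}).

Put
\begin{equation}\label{kappa}
\kappa=2\operatorname{genus}(X)-2+\sum_{x\in X}\Bigl(1-\frac1{\nu(x)}\Bigr).
\end{equation}
The Riemann--Hurwitz formula for $\pi_0$ reads
$$d(g)\,\kappa=2\operatorname{genus}(Y_g)-2+\sum_{y\in Y_g}\Bigl(1-\frac{e_0(y)}{\nu(\pi_0(y))}\Bigr).$$
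Subtracting the corresponding formula for $\pi_1$, we get
\begin{equation}\label{RH}
\bigl(d(g)-d(-g)\bigr)\kappa=\sum_{y\in Y_g}\Bigl(\frac{e_1(y)}{\nu(\pi_1(y))}-\frac{e_0(y)}{\nu(\pi_0(y))}\Bigr).
\end{equation}
By (\ref{ineq}), all terms on the right are nonnegative when $g\in M$.

If $L$ is rational, then $d(h)=d(-h)$. If $L$ is irrational, then $d(g)-d(-g)$ takes both signs on $M$, and so $\kappa=0$. In either case, the left side of (\ref{RH}) vanishes for $g=h$, and equality holds in (\ref{ineq}) at every $y\in Y_h$. The function $\nu'(y)=\nu(\pi_0(y))/e_0(y)$ is then an orbifold structure on $Y_h$ satisfying (\ref{cover}).
\end{proof}

\section{Modular function proofs}

We now uniformize the orbifold just constructed. We need the following case of Margulis's commensurator theorem, whose application to \'etale correspondences is due to Mochizuki \cite{Moc}.

\begin{theorem}[\cite{Mar}, Chapter IX]\label{margulis}
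A lattice in $\PSL_2(\RR)$ whose commensurator is not discrete is arithmetic. In particular, if it has a cusp, then it is conjugate to a group commensurable with $\PSL_2(\ZZ)$.
\end{theorem}

Recall also that the commensurator of $\PSL_2(\ZZ)$ is $\PGL_2^+(\QQ)$.

\begin{proof}[Proof of Theorem \ref{cusp}]
Let $h$ be the substitution $q\mapsto q^r$. Take $K$, $\nu$ and $\nu'$ as in (\ref{cover}), and define $\kappa$ by (\ref{kappa}). The order of vanishing in $q$ defines points $x\in X$ and $y\in Y_h$ with $\pi_0(y)=\pi_1(y)=x$. The indices $e_i=e_i(y)$ satisfy $e_1/e_0=r\ne1$. By (\ref{cover}), it follows that $\nu(x)=\nu'(y)=\infty$.

The invariant (\ref{kappa}) of $(Y_h,\nu')$ equals both $\kappa\deg\pi_0$ and $\kappa\deg\pi_1$. If $\kappa<0$, the two degrees are equal, and $y$ is the only point with $\nu'=\infty$. Then $y$ is the only point above $x$ for either map, and $e_0=\deg\pi_0=\deg\pi_1=e_1$, which is false. Hence $\kappa\ge0$.

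Remove the points where $\nu$ or $\nu'$ is infinite. The remaining orbifold on $X$ has universal cover $\widetilde X=\CC$ if $\kappa=0$, and $\widetilde X=\HH$ if $\kappa>0$. Let $\Gamma$ be its deck group. Choose the coordinate $\tau$ on $\widetilde X$ so that a punctured neighborhood of $x$ is $\{\im\tau>T\}/\ZZ$. Then $Q=e^{2\pi i\tau}$ is a local coordinate at $x$.

The coverings $\pi_0$ and $\pi_1$ lift to isomorphisms $\tau_0$ and $\tau_1$ from the universal cover of the orbifold on $Y_h$ onto $\widetilde X$. We choose them so that $e^{2\pi i\tau_k}=Q\circ\pi_k$, for $k=0,1$, on one component above a punctured neighborhood of $y$. On that component, $\tau_1-r\tau_0$ stays bounded as we approach $y$. Therefore the automorphism $\alpha=\tau_1\circ\tau_0^{-1}$ of $\widetilde X$, which commensurates $\Gamma$, has the form $\alpha(\tau)=r\tau+\beta$.

Expanding $Q$ in a uniformizer of $K$ at $x$ turns it into a Puiseux series $Q(q)$. The relation $\tau_1=r\tau_0+\beta$ becomes
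$$Q(q^r)^{e_0}=e^{2\pi ie_0\beta}\,Q(q)^{e_1}.$$
By logarithmic differentiation, $qQ'(q)/Q(q)$ is invariant under $q\mapsto q^r$, so it is constant. We conclude that
\begin{equation}\label{monomial}
Q=cq^s,\qquad s\in\QQ_{>0},\qquad c^{\,e_0-e_1}=e^{2\pi ie_0\beta}.
\end{equation}

If $\kappa=0$, then $X$ is a sphere with signature $(\infty,\infty)$ or $(2,2,\infty)$. In both cases $Q$ has degree at most two over $K$, and so $q\in\Omega$.

If $\kappa>0$, then $\beta$ is real and $|c|=1$. After a real translation of $\tau$ we may assume that $c=1$, and then $\beta\in\QQ$ by (\ref{monomial}). The commensurator of the lattice $\Gamma$ contains $\alpha$ and $\tau\mapsto\tau+1$. It therefore contains the translations by $r^n$ for all $n\in\ZZ$, and is not discrete. By Theorem \ref{margulis}, some conjugate $\delta\Gamma\delta^{-1}$ is commensurable with $\PSL_2(\ZZ)$.

Since $\delta(\infty)$ is a cusp of the latter group, we may assume that $\delta(\tau)=\lambda\tau+\mu$. The conjugates by $\delta$ of $\tau\mapsto\tau+1$ and of $\alpha$ lie in $\PGL_2^+(\QQ)$. The first shows that $\lambda\in\QQ$. The second shows that $\lambda\beta+(1-r)\mu\in\QQ$, so $\mu\in\QQ$. Thus $\Gamma$ itself is commensurable with $\PSL_2(\ZZ)$, and $j(Q)=j(q^s)$ is algebraic over $K$. As $j(q)$ is algebraic over $\CC(j(q^s))$, we obtain $j(q)\in\Omega$.
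\end{proof}

It remains to deduce the conjecture of Cohn and McKay. We quote three more results.

\begin{theorem}\label{quoted}
\begin{enumerate}
\item \emph{(Ritt \cite{Ritt}.)} If two polynomials of degree at least $2$ commute and have no common iterate, then each is affinely conjugate to a power map or, up to sign, to a Chebyshev polynomial.
\item \emph{(Vaserstein \cite{Vas}, Liehl \cite{Lie}, Serre \cite{Ser}.)} Let $\ell$ be a prime and $N\ge1$. The group generated by the matrices $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\Nt&1\end{smallmatrix}\right)$, for $t\in\ZZ[1/\ell]$, contains a principal congruence subgroup of $\mathrm{SL}_2(\ZZ[1/\ell])$.
\item \emph{(Thompson \cite{Th1}.)} Up to conjugacy, only finitely many discrete subgroups of $\PSL_2(\RR)$ have genus zero and contain a principal congruence subgroup.
\end{enumerate}
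\end{theorem}

The idea of detecting congruence subgroups through a Hecke operator and the group $\mathrm{SL}_2(\ZZ[1/\ell])$, which we use in Step 4, comes from Serre's letter in \cite{Th2}.

\begin{proof}[Proof of Theorem \ref{CMthm}]
Let $\ell\ne\ell'$ be the two primes. By Theorem \ref{main}, $f$ is algebraic over $\CC(q)$ or over $\CC(j)$.

\emph{Step 1: the algebraic case.} Suppose that $f$ is algebraic over $\CC(q)$. The ratio of the degrees of two algebraic functions does not depend on the function field in which it is computed, and it is preserved by $q\mapsto q^\ell$. Comparing $f$ with $q$, we find that $\deg f(q^\ell)=\ell\deg f$. So the field $E=\CC(f,f(q^\ell))$ satisfies
$$\ell\,[E:\CC(f)]=[E:\CC(f(q^\ell))]\le\ell+1,$$
and $E=\CC(f)$. Since $f(q^\ell)$ is integral over $\CC[f]$, we have $f(q^\ell)=R(f)$ for a polynomial $R$ of degree $\ell$.

The analogous polynomial for $\ell'$ commutes with $R$, so Theorem \ref{quoted}(1) applies. The solution with a simple pole of $f(q^\ell)=R(f)$ is unique up to rescaling $q$. For the polynomials in Ritt's list, it is a linear combination of $q^{-1}$, $1$ and $q$. Hence $f=q^{-1}+cq$, and the coefficient of $q^\ell$ gives $c^\ell=c$.

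From now on we assume that $f$ is algebraic over $\CC(j)$. In particular, $f$ converges for large $\im z$.

\emph{Step 2: $f$ is holomorphic on $\HH$.} Otherwise, its half-plane of convergence is $\im z>t$ for some $t>0$, and it has a singular point $z_0$ with $\im z_0=t$. By (\ref{modeq}), the coefficients of the monic polynomial
$$\prod_{k=0}^{\ell-1}\Bigl(Y-f\bigl(z+\tfrac k\ell\bigr)\Bigr)=\frac{\Phi_\ell(f(\ell z),Y)}{Y-f(\ell^2z)}$$
are holomorphic near $z_0$. Hence $f$ continues along every path in a small punctured disc about $z_0$, and stays bounded. One turn around $z_0$ changes $f(z)$ into some $f(z+k/\ell)$.

By the same argument, that turn changes $f(z)$ into some $f(z+k'/\ell')$. Comparing the coefficients of $q^{-1}$ gives $k/\ell\equiv k'/\ell'\pmod1$, so both numbers are integers. Thus $f$ is single-valued and bounded near $z_0$, a contradiction.

The functions $f\circ\gamma$, for $\gamma\in\PSL_2(\ZZ)$, are roots of one polynomial over $\CC(j)$. So $f$ is a modular function for a subgroup of finite index. Its full invariance group $G\subset\PSL_2(\RR)$ is then a lattice commensurable with $\PSL_2(\ZZ)$, in which the stabilizer of $\infty$ is generated by $z\mapsto z+1$.

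\emph{Step 3: $f$ is a Hauptmodul for $G$.} Let $A$ be the group of maps $z\mapsto\ell^kz+t$, with $k\in\ZZ$ and $t\in\ZZ[1/\ell]$. Consider the graph $\mathcal T$ on the functions $f\circ g$, $g\in A$, in which two functions are adjacent if $\Phi_\ell$ vanishes on them. The function $f(\ell^kz+t)$ determines $k$, which we call its level, and $t$ modulo $1$. By (\ref{modeq}), all roots of $\Phi_\ell(f\circ g,Y)$ are vertices: one has the next higher level, and $\ell$ have the next lower level. Moving upward from any vertex leads to some $f(\ell^nz)$. It follows that $\mathcal T$ is a tree.

Suppose that $f$ has a pole at a cusp $x=\gamma(\infty)\in\QQ$, where $\gamma\in\PSL_2(\ZZ)$. Inverting $f$ near $\infty$, we can write $f(\gamma z)=f(\delta(z))$ for large $\im z$, where $\delta$ is holomorphic and $\delta(z)=\lambda z+\mu+o(1)$ with $\lambda>0$. Choose $k\ge1$ such that $g(z)=x+\ell^{-k}(z-x)$ belongs to $A$. Then $\gamma^{-1}g\gamma(z)=\ell^kz+c$, with $c$ real.

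A path in $\mathcal T$ from $f$ to $f\circ g$ gives a chain of $\Phi_\ell$-relations from $f\circ\gamma=f\circ\delta$ to $f\circ g\circ\gamma$. By (\ref{modeq}), we thus have $f\circ g\circ\gamma=f\circ g'\circ\delta$ for some $g'\in A$. Since $f$ is injective modulo $\ZZ$ for large $\im z$, this gives
$$\delta(\ell^kz+c)=\ell^k\delta(z)+t$$
for some real $t$. Differentiating and iterating, we see that $\delta'$ is constant. So $\delta(z)=\lambda z+\mu$, and the same equation shows that $\mu$ is real. Hence $\gamma\delta^{-1}\in G$, and $x$ is $G$-equivalent to $\infty$. The function $f$ therefore has only one pole on the compact curve of $G$, and that pole is simple. Thus $f$ is a Hauptmodul.

\emph{Step 4: $G$ is a congruence group.} The group $A$ acts on $\mathcal T$ by composition. So does $G$, since it fixes the vertex $f$ and preserves the relation $\Phi_\ell=0$. For some $N\ge1$, the group $G$ contains $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$. Their conjugates by the powers of $z\mapsto\ell z$ generate the group of Theorem \ref{quoted}(2). Each of these conjugates fixes a vertex, and so preserves the bipartition of $\mathcal T$. Hence some principal congruence subgroup $\Gamma(m)$ of $\PSL_2(\ZZ)$ acts on $\mathcal T$ and preserves the bipartition.

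The orbit of $f$ under $\Gamma(m)$ is finite. A group of automorphisms of a tree that has a finite orbit and inverts no edge fixes a vertex, here say $f\circ g$. Then $G$ contains $g\Gamma(m)g^{-1}$, which contains a principal congruence subgroup because $g\in\PGL_2^+(\QQ)$.

\emph{Step 5: finiteness.} By Theorem \ref{quoted}(3), the groups $G$ fall into finitely many conjugacy classes, and each has finitely many cusps. Suppose that two of them are conjugate by a map fixing $\infty$. Both have translation group $\ZZ$ and are commensurable with $\PSL_2(\ZZ)$, so this map is a rational translation. Their normalized Hauptmoduln are then twists of each other. The series of Step 1 are twists of $q^{-1}$ or of $q^{-1}+q$. This proves finiteness up to twist.

Finally, fix $\ell$ and one of the Hauptmoduln $f$, and suppose that its twist by $\zeta=e^{2\pi it}$ satisfies a modular equation of order $\ell$. Then $f(\ell z+(1-\ell)t)$ has degree at most $\ell+1$ over $\CC(f)$. It is therefore invariant under a subgroup of $G$ of index at most $\ell+1$, and hence under $\left(\begin{smallmatrix}1&0\\N'&1\end{smallmatrix}\right)$, where $N'=(\ell+1)!\,N$. Conjugating by $z\mapsto\ell z+(1-\ell)t$, we find in $G$ a unipotent matrix with lower left entry $N'/\ell$ and fixed point $(1-\ell)t$. A discrete group containing $z\mapsto z+1$ has only finitely many such matrices up to conjugation by integer translations. So there are finitely many possibilities for $\zeta$, and the proof is complete.
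\end{proof}

\begin{remark}
\begin{enumerate}
\item Twists cannot be omitted from the bound that is uniform in the primes. If $\zeta^{\ell-1}=\zeta^{\ell'-1}=1$, then the twist of $j-744$ by $\zeta$ satisfies both modular equations.
\item The groups that occur need not contain any $\Gamma_0(N)$, as the groups of moonshine do. For example, the normalized Hauptmodul of $\Gamma_1(5)$ satisfies a modular equation of order $\ell$ for every prime $\ell\equiv\pm1\pmod5$. The modular invariants of Conjecture \ref{conj} must be understood to include such functions.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} B. Adamczewski and J. P. Bell, \emph{A problem about Mahler functions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017).

\bibitem{Bel} J. Bella\"iche, \emph{On self-correspondences on curves}, Algebra Number Theory \textbf{17} (2023).

\bibitem{Car} S. Carnahan, \emph{Generalized moonshine I: Genus-zero functions}, Algebra Number Theory \textbf{4} (2010).

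\bibitem{CM} H. Cohn and J. McKay, \emph{Spontaneous generation of modular invariants}, Math. Comp. \textbf{65} (1996).

\bibitem{CG} C. J. Cummins and T. Gannon, \emph{Modular equations and the genus zero property of moonshine functions}, Invent. Math. \textbf{129} (1997).

\bibitem{JKZ} S. D. Judge, W. J. Keith and F. Zanello, \emph{On the density of the odd values of the partition function}, Ann. Comb. \textbf{22} (2018).

\bibitem{Koz} D. N. Kozlov, \emph{On functions satisfying modular equations for infinitely many primes}, Canad. J. Math. \textbf{51} (1999).

\bibitem{Kri} R. Krishnamoorthy, \emph{Correspondences without a core}, Algebra Number Theory \textbf{12} (2018).

\bibitem{Lie} B. Liehl, \emph{On the group $\mathrm{SL}_2$ over orders of arithmetic type}, J. Reine Angew. Math. \textbf{323} (1981).

\bibitem{Mah} K. Mahler, \emph{On a class of non-linear functional equations connected with modular functions}, J. Austral. Math. Soc. Ser. A \textbf{22} (1976).

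\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MNS} A. Medvedev, K. D. Nguyen and T. Scanlon, \emph{Skew-invariant curves and the algebraic independence of Mahler functions}, arXiv preprint (2022).

\bibitem{Moc} S. Mochizuki, \emph{Correspondences on hyperbolic curves}, J. Pure Appl. Algebra \textbf{131} (1998).

\bibitem{Pak} F. Pakovich, \emph{On semiconjugate rational functions}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem{Ritt} J. F. Ritt, \emph{Permutable rational functions}, Trans. Amer. Math. Soc. \textbf{25} (1923).

\bibitem{SS} R. Sch\"afke and M. F. Singer, \emph{Consistent systems of linear differential and difference equations}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{Ser} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\mathrm{SL}_2$}, Ann. of Math. \textbf{92} (1970).

\bibitem{Shi} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.

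\bibitem{Th1} J. G. Thompson, \emph{A finiteness theorem for subgroups of $\mathrm{PSL}(2,\mathbf R)$ which are commensurable with $\mathrm{PSL}(2,\mathbf Z)$}, Proc. Sympos. Pure Math. \textbf{37}, Amer. Math. Soc., 1980.

\bibitem{Th2} J. G. Thompson, \emph{Hecke operators and noncongruence subgroups} (with a letter from J.-P. Serre), in: Group theory (Singapore, 1987), de Gruyter, 1989.

\bibitem{Vas} L. N. Vaserstein, \emph{The group $\mathrm{SL}_2$ over Dedekind rings of arithmetic type}, Mat. Sb. \textbf{89} (1972).

\bibitem{Wil} G. A. Willis, \emph{Tidy subgroups for commuting automorphisms of totally disconnected groups: an analogue of simultaneous triangularisation of matrices}, New York J. Math. \textbf{10} (2004).

\end{thebibliography}

\end{document}
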